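\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Variation of discrete maximal operators]{On the variation of discrete maximal operators in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $\widetilde M$ be the centered and non-centered maximal operators on $\Z^d$, $d\ge2$, associated to a convex body. Carneiro and Hughes bounded the variation of $Mf$ and $\widetilde Mf$ by $\|f\|_{l^1}$. We replace this norm by $\|\nabla f\|_{l^1}$, and prove the corresponding continuity, for $\widetilde M$ and every body, and for $M$ and a class of bodies containing all $l^p$-balls. For $M$ and a general body the inequality holds with a logarithmic loss, which cannot be reduced when $d\ge3$. In $\R^d$ the argument answers the question of Haj\l asz and Onninen for both operators and every convex body.
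\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Omega\subset\R^d$ be a bounded open convex set containing the origin, with closure $K$ and (possibly asymmetric) gauge $\|\cdot\|$. We call $B(x,t)=x+tK$ the \emph{ball} of center $x$ and radius $t$. Let $\mc Mf(x)$ be the supremum of the averages of $|f|$ over the balls centered at $x$, and $\widetilde{\mc M}f(x)$ the supremum over the balls containing $x$. After Kinnunen \cite{Ki} proved $W^{1,p}$-bounds for $p>1$, Haj\l asz and Onninen \cite{HO} asked about the endpoint inequality
\begin{equation}\label{HO}
\|\nabla\mc Mf\|_{L^1(\R^d)}\le C\|\nabla f\|_{L^1(\R^d)}.
\end{equation}

In dimension one it is due to Tanaka \cite{Ta} and Aldaz and P\'erez L\'azaro \cite{AP} for $\widetilde{\mc M}$, and to Kurka \cite{Ku} for $\mc M$. In higher dimensions, variation bounds for $\widetilde{\mc M}$ over Euclidean balls were proved for radial functions by Luiro \cite{Lu} and for characteristic functions by Weigt \cite{W1}. Weigt \cite{W2} also treated general functions for non-centered cubes. Recently OpenAI \cite{OA} proved \eqref{HO} for centered disks in the plane. Long \cite{Lo} extended this to centered $C^{1,\theta}$ bodies in all dimensions, leaving nonsmooth bodies open. To our knowledge the cases of centered cubes and of non-centered Euclidean balls have not been settled.

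\subsection{The discrete analogue}
For $f:\Z^d\to\R$ and $x\in\Z^d$ let
\[
Mf(x)=\sup_{t\ge0}\frac1{N(t)}\sum_{y\in B(x,t)\cap\Z^d}|f(y)|,
\]
where $N(t)=|K|t^d+O(t^{d-1})$ counts the lattice points of $tK$. Define $\widetilde Mf(x)$ likewise, using all balls that contain $x$, with arbitrary real centers. We write $\Delta_vf(x)=f(x+v)-f(x)$ and, on the lattice, $\nabla f=(\Delta_{e_1}f,\dots,\Delta_{e_d}f)$.

Carneiro and Hughes \cite{CH} proved that $f\mapsto\nabla Mf$ and $f\mapsto\nabla\widetilde Mf$ are bounded and continuous on $l^1(\Z^d)$, and asked in their Remark 1 for the discrete form of \eqref{HO}. For $d=1$ see \cite{BCHP,Te}, and \cite{CMP} for continuity. For $d\ge2$, Madrid \cite{Ma} found sharp constants in the bound of \cite{CH} for particular bodies, and Carneiro and Madrid \cite{CM} improved its right-hand side to $\|\nabla f\|_{l^1}^{1-a}\|f\|_{l^1}^a$ for every $0<a\le1$. We determine what happens at $a=0$, where the two operators turn out to behave differently.

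Call $\Omega$ \emph{regular} if it satisfies the following two conditions.
\begin{itemize}
\item[(R1)] The sign of $\|z+w\|-\|z\|$ changes a bounded number of times as $z$ runs along an axis-parallel lattice line, uniformly in the line and in $w\in\Z^d$.
\item[(R2)] Either (\emph{curved case}) for some $0<\gamma\le1$ we have $|\{z\in\Omega:|w\cdot\nabla\|z\||\le s\}|\le Cs^\gamma$ for all $s>0$ and $w\in\Z^d\setminus\{0\}$, or (\emph{integral case}) $\|z\|=\max_jq_j\cdot z$ for finitely many primitive vectors $q_j\in\Z^d$.
\end{itemize}
Every $l^p$-ball is regular. For $1<p<\infty$, the function $\|z+w\|^p-\|z\|^p$ is monotone in each variable, and (R2) follows by integrating first in a variable $z_j$ with $w_j\ne0$. For $p=1,\infty$ the gauge is piecewise linear and we are in the integral case.

\begin{theorem}[Variation of discrete maximal operators]\label{thm1}
Let $d\ge2$ and $\nabla f\in l^1(\Z^d)$.
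\begin{enumerate}
\item[(i)] (Centered case) If $\Omega$ is regular, then $\|\nabla Mf\|_{l^1}\le C\|\nabla f\|_{l^1}$.
\item[(ii)] (Non-centered case) For every $\Omega$ we have $\|\nabla\widetilde Mf\|_{l^1}\le C\|\nabla f\|_{l^1}$.
\end{enumerate}
Here $C=C(d,\Omega)$. In both cases, if $f_k(0)\to f(0)$ and $\nabla f_k\to\nabla f$ in $l^1$, then the gradients of the maximal functions converge in $l^1$.
\end{theorem}

Some hypothesis on $\Omega$ is necessary in (i), and the worst possible loss can be identified.

\begin{theorem}[The centered operator for general bodies]\label{thm2}
\
\begin{enumerate}
\item[(i)] For every $\Omega$ and every nonzero $f\in l^1(\Z^d)$,
\[
\|\nabla Mf\|_{l^1}\le C\|\nabla f\|_{l^1}\log\big(e+\|f\|_{l^1}/\|\nabla f\|_{l^1}\big).
\]
\item[(ii)] Let $d\ge3$, and let $\varphi\ge1$ be nondecreasing with $\varphi(s)=o(\log s)$ as $s\to\infty$. There is a symmetric $\Omega$ for which (i) fails, for every $C$, when the logarithm is replaced by $\varphi(\|f\|_{l^1}/\|\nabla f\|_{l^1})$. In particular, the discrete form of \eqref{HO} is false for some bodies.
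\end{enumerate}
\end{theorem}

This obstruction disappears in the continuum.

\begin{theorem}[The Euclidean problem]\label{thm3}
Let $d\ge2$. For every $\Omega$ and $f\in W^{1,1}(\R^d)$, the functions $\mc Mf$ and $\widetilde{\mc M}f$ belong to $W^{1,1}_{\rm loc}(\R^d)$ and satisfy \eqref{HO} with $C=C(d,\Omega)$.
\end{theorem}

The proof has two main parts. First, near each dyadic cube $f$ is monotone in a cone of directions, up to errors that are summable over all cubes. Second, along a line in such a direction, an upward crossing of a level by the maximal function is either matched with a crossing by $f$ or charged to these errors. The matching is in the spirit of Kurka's treatment of peaks \cite{Ku}, and it replaces the direction histories of \cite{OA,Lo}.

The centered case also needs an estimate at a single scale. Several of its ingredients appear in \cite{OA}: the cancellation in Lemma \ref{dec}, the comparison of windows around an optimal radius, and the sweep by nested balls through a boundary point. Concentration of normals, rather than of points, is used in \cite{Lo}. The removal of all smoothness from this estimate, and its passage to the lattice, are new here.

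\medskip
\noindent{\it Remark:} We do not characterize the bodies for which Theorem \ref{thm1}(i) holds. In particular, we do not know whether it holds for all planar bodies, or for all polytopes.

\section{Proof of Theorem \ref{thm1} - Boundedness}\label{sec2}

\subsection{Set up}
Constants depend only on $d$ and $\Omega$, and $a_-=\max\{-a,0\}$. We work simultaneously on $X=\Z^d$ and $X=\R^d$. The symbol $\int^X$ denotes a sum or an integral accordingly, and $A_Bf$ is the mean of $f$ on $B\cap X$.

Let $f\ge0$ be bounded and Lipschitz on $\R^d$, with $\nabla f\in L^1$. A lattice function is replaced by its absolute value and then extended multilinearly to each unit cube. The extension changes $\|\nabla f\|_1$ by a bounded factor.

Fix a large power of two $\ell_0$. For dyadic $\ell\ge\ell_0$ let $F_\ell(x)$ be the supremum of $A_Bf$ over the balls of radius in $[\ell,2\ell]$ that are centered at $x$, or that contain $x$, according to the case. On $\Z^d$ let $F$ be $Mf$ or $\widetilde Mf$. On $\R^d$ let $F=\max\{f,\sup_\ell F_\ell\}$. Our goal is
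\begin{equation}\label{goal}
\int^X(\Delta_eF)_-\lesssim\|\nabla f\|_1\qquad(e=\pm e_j).
\end{equation}
By translation, $f$ itself and the radii below $\ell_0$ contribute at most $\sum_{|m|\lesssim\ell_0}|\Delta_ef(x+m)|$ to the integrand. It remains to estimate $\sup_\ell(F_\ell(x)-F(x+e))_+$.

\subsubsection{Summable errors}
Let $Q$ be a dyadic cube of side $\ell\ge\ell_0$, and let $CQ$ denote a concentric dilate by a constant. Take $C_0$ so large that all the sets attached to $Q$ below lie in $C_0Q$. By the one-third trick, $C_0Q$ lies in a cube $R$ of comparable side belonging to one of finitely many shifted dyadic grids. Choose a unit vector $\sigma=\sigma_Q$ with $\sigma\cdot\int_R\nabla f=|\int_R\nabla f|$, and put
\[
d_j(R)=\sum_P\Big|\int_P\nabla f\Big|-\Big|\int_R\nabla f\Big|=\sum_P\Big(\Big|\int_P\nabla f\Big|-\sigma\cdot\int_P\nabla f\Big),
\]
where $P$ runs over the dyadic subcubes of $R$ of generation $j$.

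Let $\alpha=1/200$ and $\epsilon=\gamma/(200d)$, with $\gamma=1$ outside the curved case. Define
\[
D(Q)=\sum_{j\ge1}2^{-\alpha j/2}d_j(R),\qquad E(Q)=D(Q)+\ell^{-\epsilon}\int_R|\nabla f|.
\]
In each grid the sum $\sum_Rd_j(R)$ telescopes and is at most $j\|\nabla f\|_1$. Hence
\begin{equation}\label{sumE}
\sum_QE(Q)\lesssim\|\nabla f\|_1.
\end{equation}

Let $c_0>0$ be small, and let $\mc V$ be the set of nonzero lattice vectors of length at most a large constant. Both are dictated by \S\ref{cen} and \S\ref{noncen}. A vector $v$ is \emph{ascending} for $Q$ if $v\cdot\sigma_Q\ge c_0|v|$. Put $\delta_n=2^{-2^n}$, and let $\mc P_n$ consist of the dyadic subcubes of $R$ of relative side $\delta_n$.

\begin{lemma}\label{dec}
On $R$ there is a finite decomposition $\nabla f=\mu+\sum_{n\ge0}\rho_n$ such that $\big|\mu-|\mu|\sigma\big|\le c_0|\mu|/8$ pointwise, $\|\rho_n\|_1\lesssim\delta_n^{-\alpha}D(Q)$, and $\int_P\rho_n=0$ for $P\in\mc P_n$, $n\ge1$.
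\end{lemma}

\begin{proof}
If $D(Q)=0$, take $\mu=\nabla f$. Otherwise choose a basis whose positive cone contains $\sigma$ in its interior and lies in the cone allowed for $\mu$. The negative part of each coordinate of a vector $\xi$ is then $O(|\xi|-\sigma\cdot\xi)$. For a coordinate $g$ of $\nabla f$ we thus have
\[
\varepsilon_n:=\sum_{P\in\mc P_n}\Big(\int_Pg\Big)_-\lesssim d_{2^n}(R)\le\delta_n^{-\alpha/2}D(Q).
\]

Take $N\ge1$ with $\|g_-\|_{L^1(R)}\le\delta_N^{-\alpha}D(Q)$ and put $g_{N+1}=g$. For $n=N,\dots,1$ define $g_n$ on each $P\in\mc P_n$ as follows. It is a multiple of $(g_{n+1})_+$ if $\int_Pg\ge0$, and of $(g_{n+1})_-$ otherwise, chosen so that $\int_Pg_n=\int_Pg$. Then $\|(g_n)_-\|_1=\varepsilon_n$ and $\|g_{n+1}-g_n\|_1\le2\|(g_{n+1})_-\|_1$. Use $(g_1)_+$, $-(g_1)_-$ and $g_{n+1}-g_n$ as the coordinates of $\mu$, $\rho_0$ and $\rho_n$.
\end{proof}

For a vector field $Y$ and $n\ge1$ we have $|\int Y\cdot\rho_n|\le\int\osc_nY\,|\rho_n|$, where $\osc_n$ is the oscillation on the cubes of $\mc P_n$. In particular, when $\ell=D(Q)=1$ and $s\lesssim1$,
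\begin{equation}\label{lip}
|Y|\lesssim s,\ \ \operatorname{Lip}Y\lesssim1\quad\Longrightarrow\quad\sum_n\Big|\int Y\cdot\rho_n\Big|\lesssim\sum_n\min\{s,\delta_n\}\delta_n^{-\alpha}\lesssim s^{1-\alpha}.
\end{equation}

\begin{lemma}[Approximate monotonicity]\label{mono}
If $|z|\lesssim\ell$ and $z\cdot\sigma\ge c_0|z|/2$, then $\int_{CQ}(\Delta_zf)_-\lesssim\ell D(Q)$. In the lattice setting, for such $z\in\Z^d$, we have $\sum_{CQ\cap\Z^d}(\Delta_zf)_-\lesssim\ell E(Q)$.
\end{lemma}

\begin{proof}
Rescale to $\ell=1$. Let $\xi$ be a random vector with a smooth bump density on $\{|\xi-z/2|\le c|z|\}$, with $c$ so small that $\xi\cdot\mu\ge0$ and $(z-\xi)\cdot\mu\ge0$. Then
\[
\Delta_zf(y)=\int_0^1\mathbb E\big[\xi\cdot\nabla f(y+s\xi)+(z-\xi)\cdot\nabla f(y+z-s(z-\xi))\big]\dd s.
\]
The contribution of $\mu$ is nonnegative. For fixed $s$, each term is a convolution with a bump at scale $\tau=s|z|$ of $L^1$-norm $O(|z|)$. So $\rho_n$ contributes $O(|z|\min\{1,\delta_n/\tau\}\|\rho_n\|_1)$ in $L^1(\mathrm dy)$. The sum over $n$ is $O(|z|\tau^{-\alpha}D(Q))$, which we integrate in $s$.

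Replacing the integral by a lattice sum costs $O(\int_R|\nabla f|)=O(\ell E(Q))$.
\end{proof}

\subsection{The crossing argument}

\begin{lemma}\label{cross}
Let $v\in\mc V$, and let $G_\ell\le F_\ell$ be measurable functions satisfying
\begin{equation}\label{single}
\int^X_{CQ}(\Delta_vG_\ell)_-\lesssim E(Q)\quad\text{whenever $Q$ has side $\ell$ and $v$ is ascending for $Q$.}
\end{equation}
Let $U_v(x)$ be the supremum of $(G_\ell(x+v)-F(x))_+$ over those cubes $Q$ with $x\in3Q$, and zero if there are none. Then
\[
\int^XU_v\le\int^X(\Delta_vf)_++C\sum_QE(Q).
\]
\end{lemma}

\begin{proof}
Fix a progression $\Pi=x_0+\Z v$. The sum of $U_v$ over $\Pi$ is the integral over $\lambda$ of the number of $x\in\Pi$ with $F(x)\le\lambda<F(x)+U_v(x)$. For such an $x$ pick a cube $Q$ as in the statement with $G_\ell(x+v)>\lambda$. Let $I$ be the maximal run $x+v,x+2v,\dots$ on which $F>\lambda$. Different points $x$ have disjoint runs. Put $m=C_1\ell$, with $C_1$ a large integer. There are three possibilities.

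(a) \emph{$f>\lambda$ somewhere on $I$.} Since $f(x)\le\lambda$, there is $y$ with $y+v\in I$ and $f(y)\le\lambda<f(y+v)$. These points contribute at most $\sum_\Pi(\Delta_vf)_+$.

(b) \emph{$I$ has fewer than $3m$ points.} Then some $y\in I\cap CQ$ has $G_\ell(y+v)\le\lambda<G_\ell(y)$. For a given $Q$ these points contribute at most $\sum_{\Pi\cap CQ}(\Delta_vG_\ell)_-$, and \eqref{single} applies.

(c) \emph{$I$ has at least $3m$ points and $f\le\lambda$ on $I$.} For given $Q$ and $\lambda$ this happens for at most one $x\in\Pi$. Let $Q'=\bigcup_{m\le i\le2m}(3Q+iv)$ and $s_Q=\sup_{4Q\cap X}F_\ell$. The set $\Pi\cap Q'$ has at least $m$ points. They all lie in $I$, so they satisfy $f(y)\le\lambda<s_Q$. Hence the contribution of $Q$ is at most $m^{-1}\sum_{\Pi\cap Q'}(s_Q-f)_+$.

The balls defining $s_Q$ lie in a dilate $C'Q$, with $C'$ independent of $C_1$. For large $C_1$, Lemma \ref{mono} applies to $z=y-y'$ for all $y\in Q'$ and $y'\in C'Q$. Therefore
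\[
\frac1m\int_{Q'}^X(s_Q-f)_+\lesssim\ell^{-d-1}\int^X_{Q'}\int^X_{C'Q}(f(y')-f(y))_+\lesssim E(Q).
\]
Summing, or integrating, over the progressions completes the proof.
\end{proof}

\subsection{Centered case}\label{cen}
We use the following result, proved in Section \ref{sec3}.

\begin{proposition}[Single-scale estimate]\label{prop}
In the centered case, \eqref{single} holds with $G_\ell=F_\ell$ for all $v\in\mc V$, provided that $X=\R^d$, or that $X=\Z^d$ and $\Omega$ is regular.
\end{proposition}

Given $Q$ and $e$, take a lattice vector $v$ closest to a large fixed multiple of $\sigma_Q$. Then $v$ and $v+e$ are ascending elements of $\mc V$. For $x\in Q$, adding and subtracting $F_\ell(x+e+v)$ gives
\[
F_\ell(x)-F(x+e)\le(\Delta_{v+e}F_\ell(x))_-+U_v(x+e).
\]
Now \eqref{goal} follows from Proposition \ref{prop}, Lemma \ref{cross} and \eqref{sumE}.

\subsection{Non-centered case}\label{noncen}
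Let $m=\lceil c_1\ell\rceil$ with $c_1$ small. For $v\in\mc V$ let $\Phi(x)$ be the supremum of $A_Bf$ over the balls of radius in $[\ell,2\ell]$ that contain $x,x-v,\dots,x-(m-1)v$. Put
\[
G_\ell^v(x)=\max_{0\le i<m}\Phi(x+iv).
\]
Then $G^v_\ell=G^{-v}_\ell\le F_\ell$.

We check \eqref{single}. If $v$ is ascending, translating balls and using Lemma \ref{mono} gives $\Phi(x+mv)\ge\Phi(x)-C\ell^{1-d}E(Q)$ on $CQ$. Hence
\[
G^v_\ell(x+iv)\ge G_\ell^v(x)-C\ell^{1-d}E(Q)\qquad(0\le i\le m).
\]
On this range $i\mapsto G_\ell^v(x+iv)$ is the maximum of the nonincreasing sequence $\max_{i\le j<m}\Phi(x+jv)$ and the nondecreasing sequence $\max_{m\le j<m+i}\Phi(x+jv)$. So it first decreases and then increases, and its total decrease is $O(\ell^{1-d}E(Q))$. Adding over such blocks proves \eqref{single}.

Now let $x\in Q$ lie in a ball $B$ of radius in $[\ell,2\ell]$. By convexity, $B$ contains a cone with vertex $x$, fixed aperture and height $c\ell$. If $c_0$ is small, this cone has a subcone of fixed aperture whose directions $z$ satisfy $|z\cdot\sigma_Q|\ge c_0|z|$. Choose a sufficiently long $v\in\mc V$ well inside the subcone. Then $x+e+iv\in B$ for $1\le i\le m$, so
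\[
A_Bf-F(x+e)\le G_\ell^v(x+e+v)-F(x+e).
\]
If $v$ is ascending, this is at most $U_v(x+e)$. Otherwise $-v$ is ascending, and it is at most $(\Delta_{-v}G_\ell^{-v}(x+e+v))_-$. Thus \eqref{goal} follows from \eqref{single}, Lemma \ref{cross} and \eqref{sumE}.

\section{Proof of Theorem \ref{thm1} - The single-scale estimate}\label{sec3}

Let $p=\nabla\|\cdot\|$, which exists almost everywhere. Let $\mathrm d\omega$ be the probability measure on $\partial K$ for which $y=t\omega$ gives $\mathrm dy=d|K|t^{d-1}\dd t\dd\omega$. Put
\[
\kappa_r(z)=\frac1r\sum_j\big(\|z+re_j\|+\|z-re_j\|-2\|z\|\big).
\]
This is nonnegative and nondecreasing in $r$. Its integral over a bounded set is $O(r)$, since $p_j$ is bounded and monotone in $z_j$. Convexity gives
\[
p(z')\cdot(z\pm re_j)\le\|z\pm re_j\|\le\|z\|\pm rp_j(z)+r\kappa_r(z),
\]
and hence
\begin{equation}\label{kappa}
|p(z)-p(z')|\lesssim\kappa_r(z)+\frac{\|z\|-p(z')\cdot z}{r}.
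\end{equation}
Since $\|z\|-p(z')\cdot z\le|p(z)-p(z')||z-z'|$, the last term can be dropped when $|z-z'|\le cr$.

\subsection{Euclidean case}
We prove the stronger statement
\begin{equation}\label{eucl}
\int_{CQ}(\partial_vF_\ell)_-\lesssim D(Q)\qquad\text{for ascending }v.
\end{equation}

\subsubsection{Set up}
If $D(Q)=0$, then $\partial_vf\ge0$ and there is nothing to prove. So normalize $\ell=D(Q)=|v|=1$. It suffices to integrate over a cube $Q_0$ so small that $B(x,\frac12)\subset B(x',\frac34)$ for $x,x'\in Q_0$.

For $x\in Q_0$ write
\[
\phi(y)=\|y-x\|,\quad\theta(y)=v\cdot p(y-x),\quad u(t)=u(x,t)=A_{B(x,t)}f,\quad V(t)=\int_{B(x,t)}|\mu|.
\]
Let $t_*=t_*(x)$ be the least maximizer of $u$ on $[1,2]$, and let $u_*=u(t_*)$. By the divergence theorem,
\begin{equation}\label{ag}
\begin{aligned}
a(t)&:=\int f(x+t\omega)\,v\cdot p(\omega)\dd\omega=\frac{t^{1-d}}{d|K|}\int_{B(x,t)}\partial_vf,\\
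g(t)&:=\int f(x+t\omega)\dd\omega-u_*=u(t)-u_*+\frac{t^{-d}}{d|K|}\int_{B(x,t)}(y-x)\cdot\nabla f.
\end{aligned}
\end{equation}
At almost every $x$ we have $\partial_vF_1(x)=(d/t_*)\,a(t_*)$, so we need a lower bound for $a(t_*)$. The last term in \eqref{ag} equals $tu'(t)/d$. Thus $g(t_*)=0$ if $1<t_*<2$, and \eqref{lip} gives
\begin{equation}\label{du}
|u(r')-u(r)|\lesssim(r'-r)V(r')+(r'-r)^{1-\alpha}\qquad(\tfrac14\le r\le r'\le3).
\end{equation}
A subscript $I$ will denote the mean over an interval $I$ with respect to $t^{d-1}\mathrm dt$, or the value at $I$ if $I$ is a point. We have
\begin{equation}\label{gI}
g_{[r,r']}=\frac{r'^d(u(r')-u_*)-r^d(u(r)-u_*)}{r'^d-r^d}.
\end{equation}

\subsubsection{Windows}
Fix a large $n_0$. Call $n>n_0$ \emph{active} at $x$ if
\[
\int_{\{|\phi-t_*|\le C\delta_n\}}|\rho_n|\ge\delta_n^\alpha,
\]
where $C$ is such that this shell contains all cubes of $\mc P_n$ meeting $\{|\phi-t_*|\le2\delta_n\}$. Declare $n_0$ active. For $n_0\le m\le\infty$ let $m^*$ be the largest active index not exceeding $m$, which is finite.

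An \emph{$m$-window} is an interval $I\subset[t_*-2\delta_m,t_*+\delta_m]$ with $|I|\ge\delta_m/2$, where $\delta_\infty=0$. Call it \emph{$n$-admissible} if $m^*\le n$. Put
\[
\nu_n=\Big(|\mu|+\sum_{i\le n}|\rho_i|\Big)\mathrm dy,\qquad\beta_n(x)=\sum_{i>n}\int\kappa_{C\delta_i}(y-x)|\rho_i(y)|\dd y,
\]
so that $\int_{Q_0}\beta_n\lesssim\delta_n$.

\begin{lemma}\label{win}
Let $I,I'$ be $n$-admissible, let $S=\{y:\phi(y)\in\operatorname{conv}(I\cup I')\}$, and let $|\vartheta|\lesssim1$. With constants independent of $n_0$,
\begin{gather}
a_I\ge cV(\inf I)-C\delta_n^{-\alpha},\qquad|g_I|\lesssim V(\sup I)+\delta_n^{-\alpha}+\sup_I|u-u_*|,\label{W1}\\
|g_I-g_{I'}|\lesssim\nu_n(S)+\delta_n^\alpha,\label{W2}\\
|(a-\vartheta g)_I-(a-\vartheta g)_{I'}|\lesssim\int_S|\theta-\vartheta|\dd\nu_n+\delta_n^\alpha+\beta_n(x).\label{W3}
\end{gather}
\end{lemma}

\begin{proof}
Let $I$ be an $m$-window with $m^*\le n$. Let $\chi(s)$ be the measure of $[s,\infty)$ for a probability on $I$ with density $O(1/|I|)$, or for the unit mass at $t_*$ if $m=\infty$.

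If $n<i\le m$, then $i$ is inactive, and $\chi\circ\phi$ is constant on the cubes of $\mc P_i$ that miss $\{|\phi-t_*|\le2\delta_i\}$. If $i>m$, then $\osc_i(\chi\circ\phi)\lesssim\delta_i/\delta_m\le\delta_i^{1/2}$. Hence
\begin{equation}\label{high}
\sum_{i>n}\int\osc_i(\chi\circ\phi)\,|\rho_i|\lesssim\sum_{i>n}\delta_i^\alpha\lesssim\delta_n^\alpha.
\end{equation}

Averaging the right-hand sides of \eqref{ag} produces integrals of $\nabla f$ against $\chi(\phi)v$ and $\chi(\phi)(y-x)$. This gives \eqref{W1}, because $v\cdot\mu\gtrsim|\mu|$ and $\sum_{i\le n}\|\rho_i\|_1\lesssim\delta_n^{-\alpha}$.

Next, let $\chi,\chi'$ correspond to the means over $I,I'$. Differentiating the boundary integrals in \eqref{ag} with respect to $t$, we find
\[
(a-\vartheta g)_I-(a-\vartheta g)_{I'}=\frac1{d|K|}\int(\chi-\chi')(\phi)\,\phi^{-d}(\theta-\vartheta)\,(y-x)\cdot\nabla f\dd y.
\]
For $\mu$ and the $\rho_i$ with $i\le n$ take absolute values. For $i>n$ use \eqref{high} and the bound $\osc_i\theta\lesssim\kappa_{C\delta_i}(y-x)$ from \eqref{kappa}. This proves \eqref{W3}. The same identity without the factor $\theta-\vartheta$ proves \eqref{W2}.
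\end{proof}

\subsubsection{The concentration argument}
For $n>n_0$ put
\[
\delta=\delta_{n-1}=\delta_n^{1/2},\qquad T_0=C_2\delta_n^{-\alpha},\qquad T_1=\delta^{-1/8}.
\]
The constant $C_2$ is fixed below, before $n_0$. Call $x$ \emph{light} if some $r\in[t_*-\delta,t_*]$ satisfies $V(r)\le T_0$ and $u(r)\ge u_*-1$.

\begin{lemma}\label{conc}
There is a set $X_n$ with $|X_n|\lesssim\delta_n^{3\alpha}$ and the following property. If $x\in Q_0\setminus X_n$ is light and $n$ is active at $x$, then $\beta_n(x)\le\delta_n^\alpha$, and there is $\vartheta=O(1)$ such that
\begin{enumerate}
\item[(a)] $1+2\delta\le t_*\le2-\delta$;
\item[(b)] $\displaystyle\int_{\{|\phi-t_*|\le2\delta,\ V(\phi)\le T_1\}}|\theta-\vartheta|\dd\nu_n\le\delta^{1/8}$;
\item[(c)] $\vartheta\le\delta^{1/20}$ or $V(t_*+\delta)\le T_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y_0\in R$ let $Y(y_0)$ be the set of light $x$ with $|\phi(y_0)-t_*|\le\delta$ for which one of (a)--(c) fails with $\vartheta=\theta(y_0)$. We claim that $|Y(y_0)|\lesssim\delta^{1/20}$. Granting this, let $X_n$ consist of the $x$ for which
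\[
\beta_n(x)>\delta_n^\alpha\qquad\text{or}\qquad\int_{\{y_0:\,x\in Y(y_0)\}}|\rho_n|\ge\delta_n^\alpha.
\]
Markov's inequality gives $|X_n|\lesssim\delta_n^{1/40-2\alpha}=\delta_n^{3\alpha}$. Outside $X_n$, the activity of $n$ provides a suitable $y_0$. It remains to prove the claim.

If (a) fails, then $\|y_0-x\|$ is within $3\delta$ of $1$ or $2$. This confines $x$ to a set of measure $O(\delta)$.

For (b), let $S_x=\{y:|\phi(y)-\phi(y_0)|\le3\delta,\ V(\phi(y))\le T_1\}$. Every ball with $V\le T_1$ has $\nu_n$-measure at most $2T_1$, so $\nu_n(S_x)\le2T_1$. Write $x=y_0-s\omega$ with $s\approx1$, and fix $\omega\in\partial K$. The function $h_y(s)=\|y-y_0+s\omega\|-s$ is nonincreasing, with $-h_y'(s)=1-p(y-x)\cdot\omega$.

For fixed $r$, the balls $\{y:h_y(s)\le r\}$ increase with $s$. Hence the points $y$ that satisfy $h_y(s)=r$ and $y\in S_x$ for some $s$ lie in a set of $\nu_n$-measure at most $2T_1$. Changing variables from $s$ to $r=h_y(s)\in[-3\delta,3\delta]$, we get
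\[
\int\!\!\int_{S_x}\big(1-p(y-x)\cdot\omega\big)\dd\nu_n(y)\dd s\le12\,\delta T_1.
\]
Integrate in $\omega$ and use \eqref{kappa} with $z=y_0-x$ and $r=\delta^{1/2}$. It follows that
\[
\int\!\!\int_{S_x}|\theta-\theta(y_0)|\dd\nu_n\dd x\lesssim\delta^{1/2}T_1=\delta^{3/8}.
\]
So (b) fails on a set of measure $O(\delta^{1/4})$.

For (c), first let $x',x''$ be light points, and let $r'$ be the radius that makes $x'$ light. Then
\begin{equation}\label{light}
F_1(x'')\le u(x',t)+CT_0\qquad(1\le t\le r').
\end{equation}
To see this, let $\bar u(z)$ be the mean of $u(z,t)$ over $\frac14\le t\le\frac12$. By \eqref{lip} and the choice of $Q_0$ we have $|\nabla\bar u|\lesssim T_0$ on $Q_0$. By \eqref{du}, both $F_1(x'')-\bar u(x'')$ and $u(x',t)-\bar u(x')$ are $O(T_0)$.

Suppose now that (c) fails at three points $x',x,x''\in Y(y_0)$, lying in this order on a line of direction $v$, with gaps at least $C\delta^{1/20}$. Put $\eta=\delta^{1/10}$. Since $\theta(y_0)>\delta^{1/20}$ at $x$, convexity gives $\|y_0-x'\|\ge\|y_0-x\|+C\eta$. Hence $r'\ge t_*(x)+C\eta-3\delta$.

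For large $C$ we can therefore find an interval $J\subset[1,r']$ of length $\eta$ such that $B(x+sv,t)\supset B(x,t_*+\delta)$ for $t\in J$ and $|s|\le\eta$. By Lemma \ref{mono} and \eqref{light},
\[
u(x+\eta v,t)-u(x-\eta v,t)\le u(x'',t)-u(x',t)+O(1)\lesssim T_0\qquad(t\in J).
\]
The mean of the left-hand side over $J$ is the integral of $\partial_vf$ against a nonnegative weight. This weight has bounded Lipschitz constant and is $\gtrsim\eta$ on $B(x,t_*+\delta)$. By \eqref{lip}, we get $V(t_*+\delta)\lesssim T_0/\eta\lesssim\delta^{-0.11}$ at $x$. For large $n_0$ this is less than $T_1$, a contradiction. So on each such line (c) fails on a set of length $O(\delta^{1/20})$.
\end{proof}

\subsubsection{The iteration}
Fix $x$. We pass from $t_*$ to wider and wider windows. A \emph{state} is a pair $(m,\vartheta)$, with associated quantities
\[
r=t_*-\delta_m,\qquad I=[t_*-2\delta_m,r],\qquad W=(a-\vartheta g)_I,
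\]
such that
\begin{equation}\label{state}
u_*-u(r)\le\delta_m^{3/4}\qquad\text{and}\qquad W\ge cV(r)-C_3\delta_{m^*}^{-\alpha}.
\end{equation}
If $m<\infty$, we also require (a) and (b) of Lemma \ref{conc} for the index $m+1$. Here $c$ and $C_3-2$ are the constants in the first inequality of \eqref{W1}, and we set $C_2=C_3/c$. The initial state is $(\infty,0)$, with $W=a(t_*)$.

Given a state, let $n=m^*$. We stop if $n=n_0$, if $V(r)>T_0$, or if $x\in X_n$. In each case \eqref{state} gives
\begin{equation}\label{stop}
W\ge-C\Big(1+\sum_{i>n_0}\delta_i^{-\alpha}\mathbf 1_{X_i}(x)\Big).
\end{equation}
Otherwise $x$ is light, and Lemma \ref{conc} provides a number $\vartheta'$. We show that $(n-1,\vartheta')$ is a state and that its value $W'$ satisfies $|W-W'|\lesssim\delta_n^\alpha$.

First we change $\vartheta$ to $\vartheta'$. If $m=\infty$, then $g_I=0$ by (a). If $m<\infty$, let
\[
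\mathfrak m=\nu_n\{|\phi-t_*|\le2\delta_m,\ V(\phi)\le T_1\}.
\]
Property (b) for the indices $m+1$ and $n$ gives $|\vartheta-\vartheta'|\,\mathfrak m\le2\delta^{1/8}$. Moreover $|g_I|\lesssim\mathfrak m+\delta_n^\alpha$, for the following reason.
\begin{itemize}
\item If $V(t_*+\delta_m)>T_1$, then $\mathfrak m\ge T_1-T_0\ge T_0$, while $|g_I|\lesssim T_0$ by \eqref{W1} and \eqref{du}.
\item Otherwise we use \eqref{W2} to compare $I$ with $[r,t_*]$ and $[t_*,t_*+\delta_m]$, noting that $g_{[r,t_*]}\ge0\ge g_{[t_*,t_*+\delta_m]}$ by \eqref{gI}.
\end{itemize}
Thus $|(\vartheta-\vartheta')g_I|\lesssim\delta_n^\alpha$. The old and new windows are both $n$-admissible and lie where $V\le T_0$. So \eqref{W3} and (b) give $|W-W'|\lesssim\delta_n^\alpha$.

The first inequality of \eqref{state} for the new state follows from \eqref{du}, since $\delta_m\le\delta^2$ and $\delta T_0\lesssim\delta^{1-2\alpha}$. For the second we choose an $(n-1)$-window $J$ with $\vartheta'g_J\le1$.
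\begin{itemize}
\item If $\vartheta'\le\delta^{1/20}$, take $J=[t_*-\delta,r]$. Then $g_J\ge-C\delta^{1/2}$ by \eqref{gI} and \eqref{state}, and $|g_J|\lesssim T_0$ as before. Hence $\vartheta'g_J\lesssim\delta^{1/2}+\delta^{1/20}T_0$, which is small for large $n_0$.
\item If $\vartheta'>\delta^{1/20}$, take $J=[t_*,t_*+\delta]$. Then $g_J\le0$ by \eqref{gI}.
\end{itemize}
In both cases $V\le T_1$ on $J$, in the second by (c). Therefore \eqref{W3} and (b) give $W'\ge(a-\vartheta'g)_J-1\ge a_J-2$. Applying \eqref{W1} to $J$ with the index $(n-1)^*$ yields \eqref{state}.

\subsubsection{Conclusion}
The process stops after finitely many steps, and the total change in $W$ is $O(\sum_n\delta_n^\alpha)=O(1)$. So $a(t_*)$ also satisfies the lower bound \eqref{stop}. Since $\sum_i\delta_i^{-\alpha}|X_i|\lesssim1$, this proves \eqref{eucl}.

\subsection{Lattice case}

\subsubsection{Set up}
Let $\Omega$ be regular. Normalize $\int_R|\nabla f|=1$ and subtract the mean of $f$ on $R$. Then $\int_R|f|\lesssim\ell$ and $|F_\ell|\lesssim\ell^{1-d}$ near $Q$. We keep the notation $\phi(y)=\|y-x\|$. Integration along rays gives, for any cone $Z$ with vertex $x$, $\ell\le t\le2\ell$ and $0<s\le\ell/4$,
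\begin{equation}\label{trace}
\frac1s\int_{Z\cap\{|\phi-t|\le s\}}|h|\lesssim\int_{Z\cap B(x,3\ell)}\big(|\nabla h|+|h|/\ell\big).
\end{equation}
With $h=f$ and the asymptotics of $N(t)$, this shows that $F_\ell(x)$ differs by $O(\ell^{-d})$ from its Euclidean counterpart at any point within bounded distance of $x$.

Put $L=\lfloor\ell^\epsilon\rfloor$ and $\Lambda=\ell^{1/10}$. By the last remark and \eqref{eucl},
\[
|\Delta_vF_\ell|\lesssim\ell^{-d},\qquad\frac1L\sum_{x\in CQ}\big(F_\ell(x-Lv)-F_\ell(x)\big)_+\lesssim D(Q)+\frac1L.
\]
It therefore suffices to show that, apart from $O(\ell^{d-\epsilon})$ exceptional points $x\in CQ$,
\begin{equation}\label{three}
(\Delta_vF_\ell(x))_-\lesssim\frac1L\big(F_\ell(x-Lv)-F_\ell(x)\big)_++\frac{\ell^{-d}}L.
\end{equation}

Let $t$ be an optimal radius at $x$, taken to be an integer in the integral case, and let $u_*=F_\ell(x)$. We shall find radii $\tau_1,\tau_{-L}\in[\ell,2\ell]$ such that the lattice sums $H_i=\sum_{B(x+iv,\tau_i)}(f-u_*)$ satisfy
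\begin{equation}\label{H}
H_1+H_{-L}/L\ge-C/L.
\end{equation}
This implies \eqref{three}, because $H_i\le N(\tau_i)(F_\ell(x+iv)-u_*)$.

Take a smooth partition of unity $\{\psi_P\}$ at scale $\Lambda$, subordinate to boundedly overlapping cubes $P$. Put $f^\flat=\sum_Pf_P\psi_P$, where $f_P$ is the mean of $f$ on $P$. By Poincar\'e's inequality,
\begin{equation}\label{flat}
\sum|f-f^\flat|\lesssim\Lambda,\qquad|\nabla^jf^\flat(y)|\lesssim\Lambda^{1-j-d}\int_{|y'-y|\le C\Lambda}|\nabla f|\quad(j=1,2).
\end{equation}
The sum is over the lattice points of a dilate of $Q$ that contains all the balls $B(x,3\ell)$. Give these points the weights $\pi=|f-f^\flat|+\ell^{-d}$, whose total is $O(\Lambda)$.

\subsubsection{Choice of the radii}
Write $\phi_i(y)=\|y-x-iv\|$. Say that $y,y'$ are \emph{swapped} if the sign of $\phi_i(y)-\phi_i(y')$ is not the same for $i=0,1,-L$. By (R1), a given pair is swapped for $O(L\ell^{d-1})$ points $x$. The quantity
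\[
q(y)=\phi_1(y)-\phi_0(y)+(\phi_{-L}(y)-\phi_0(y))/L
\]
is nonnegative by convexity. Its sum over $x$ telescopes along progressions and is $O(L\ell^{d-1})$.

Call $y$ \emph{stable} if $q(y)\le\ell^{-1/4}$ and the points swapped with $y$ have weight at most $\ell^{-1/4}$. The weight of the unstable points has mean $O(\ell^{-3/4}\Lambda^2L)$ over $x$. The weight of the points for which $\phi$ is within $CL$ of $\ell$ or $2\ell$ has mean $O(\Lambda L/\ell)$. Discarding exceptional $x$, we may assume that both weights are at most $\ell^{-1/4}$.

We now choose $\tau_1,\tau_{-L}$ so that
\begin{equation}\label{tau}
\begin{gathered}
|\tau_i-t|\lesssim|i|,\qquad|\tau_1-t+(\tau_{-L}-t)/L|\le\ell^{-1/4},\\
\pi\big(B(x+iv,\tau_i)\,\triangle\,B(x,t)\big)\le3\ell^{-1/4}.
\end{gathered}
\end{equation}
If $t$ is within $O(L)$ of $\ell$ or $2\ell$, take $\tau_i=t$.

Otherwise let $y_1$ be a stable point with the largest $\phi\le t$, and $y_2$ one with the least $\phi>t$. Both exist because $\pi\ge\ell^{-d}$. Write $t=(1-\lambda)\phi_0(y_1)+\lambda\phi_0(y_2)$ with $0\le\lambda<1$, and put
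\[
\tau_i=(1-\lambda)\phi_i(y_1)+\lambda\phi_i(y_2).
\]
A stable point swapped with neither $y_1$ nor $y_2$ lies in $B(x+iv,\tau_i)$ exactly when it lies in $B(x,t)$. This gives \eqref{tau}.

In the integral case we replace $\phi_i(y_2)$ by $\phi_i(y_2)-1$ in both convex combinations and allow $\lambda=1$. The last bound in \eqref{tau} then remains true when $\tau_i$ is rounded up or down to an integer.

\subsubsection{Equidistribution in thin shells}
Let $g=f^\flat-u_*=\sum_P(f_P-u_*)\psi_P$ and $b=L^{-1}\sum_{t<\phi\le t+L}g$. We claim that $|b|\lesssim1$ and that, for non-exceptional $x$,
\begin{equation}\label{equi}
\sum_{r<\phi\le r'}g=(r'-r)b+O(1/L).
\end{equation}
Here $|r-t|\lesssim L$ and $0\le r'-r\lesssim1$, and $r,r'$ are integers in the integral case.

Let $Z$ be the cone over those $\omega\in\partial K$ for which one of the following holds: $p(\omega)$ does not exist; $\kappa_{C\Lambda/\ell}(\omega)>\ell^{-1/2}$; or, in the curved case, $|p(\omega)\cdot w|<\ell^{-1/100}$ for some $w\in\Z^d$ with $0<|w|_\infty\le L$. Since $\kappa_s(\omega)\le\kappa_{2s}(s'\omega)$ for $1\le s'\le2$, condition (R2) gives
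\[
|Z\cap K|\lesssim\Lambda\ell^{-1/2}+L^d\ell^{-\gamma/100}\lesssim\ell^{-2\epsilon}.
\]

Consider a cube $P$ that meets $\{|\phi-t|\lesssim L\}$ and is not contained in $x+Z$. By \eqref{kappa}, we have $\nabla\phi=p(\omega)+O(\ell^{-1/2})$ on $2P$ for some $\omega\notin Z$.
\begin{itemize}
\item In the curved case, the pigeonhole principle gives a lattice vector $w$ with $0<|w|_\infty\le L$ for which $s=p(\omega)\cdot w$ satisfies $\ell^{-1/100}\le s\lesssim1/L$. Put $s'=s$.
\item In the integral case, $\nabla\phi$ is a constant primitive vector on $2P$. Choose a bounded lattice vector $w$ with $s=p(\omega)\cdot w=1$, and put $s'=0$.
\end{itemize}
For $y\in P$ and $|j|\lesssim L/s$ we then have
\[
|\phi(y+jw)-\phi(y)-js|\le s',\qquad|jw|/\Lambda\lesssim1/L.
\]

A shell of bounded width has $O(\Lambda^{d-1})$ lattice points in $2P$. Translation by $jw$ thus shows that, up to an error $O(\Lambda^{d-1}/L)$, the sum $\sum_{r<\phi\le r'}\psi_P$ lies between the sums of $\psi_P$ over the two shells
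\[
\{r+js\pm s'<\phi\le r'+js\mp s'\}.
\]
Average over the $j$ with $t\le r+js<t+L$. A point with $t+C\le\phi\le t+L-C$ receives the weight $(r'-r+O(s'))/L$. The remaining $O(\Lambda^{d-1})$ relevant points receive weight $O(1/L)$. Hence
\[
\sum_{r<\phi\le r'}\psi_P=\frac{r'-r}L\sum_{t<\phi\le t+L}\psi_P+O(\Lambda^{d-1}/L).
\]
For $P\subset x+Z$ the same holds trivially with error $O(\Lambda^{d-1})$.

By \eqref{trace} with $h=f-u_*$, the sum of $|f_P-u_*|\Lambda^{d-1}$ over all the cubes near the shell is $O(1)$. In particular $|b|\lesssim1$. The part coming from the cubes $P\subset x+Z$ is
\[
\lesssim\int_{(x+Z)\cap B(x,3\ell)}\big(|\nabla f|+|f|/\ell+\ell^{-d}\big).
\]
On each unit cube the supremum of this integrand is comparable to its mean, because $f$ is multilinear. So the mean of the integral over $x$ is $O(|Z\cap K|)=O(\ell^{-2\epsilon})$. It is therefore at most $1/L$ for non-exceptional $x$, which proves \eqref{equi}.

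\subsubsection{Conclusion}
In the integral case, round each $\tau_i$ so that $b\tau_i$ does not decrease. We have $\sum_{B(x,t)}(f-u_*)=0$, so the last bound in \eqref{tau} gives
\[
H_i=\sum_{B(x,\tau_i)}g(\cdot+iv)-\sum_{B(x,t)}g+O(\ell^{-1/4}).
\]
Put $a=\sum_{B(x,t)}\partial_vg$. By \eqref{flat}, Taylor's formula lets us replace the first sum by $\sum_{B(x,\tau_i)}g+ia$, with error $O(i^2/\Lambda)$. Applying \eqref{equi} $O(|i|)$ times, we obtain
\[
H_i=ia+(\tau_i-t)b+O(|i|/L).
\]
Together with \eqref{tau} this proves \eqref{H}. Proposition \ref{prop}, and with it \eqref{goal}, is now established.

\section{Proof of Theorem \ref{thm1} - Continuity}

Both cases are treated together. The hypotheses give $f_k\to f$ uniformly. By generalized dominated convergence they persist for $|f_k|$ and $|f|$, so we may assume $f_k,f\ge0$. The corresponding maximal functions $F^k$ converge uniformly to $F$. It suffices to show that the tails of $\nabla F^k$ are uniformly small for large $k$.

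Since $d\ge2$, the lattice points outside a cube form a connected set. Hence $f$ has a limit at infinity, and $F$ has the same limit. Given $\eta>0$, for large $\varrho$ and $k$ the values of $F^k$ on $\{|x|>\varrho/2\}$ thus lie in an interval of length $\eta$.

Repeat the argument of Section \ref{sec2} for the points $|x|>\varrho$ only. In case (a) of Lemma \ref{cross} the level $\lambda$ is now confined to that interval. We obtain
\begin{equation}\label{tail}
\sum_{|x|>\varrho}|\nabla F^k|\lesssim\sum_{|y|>\varrho/2}|\nabla f_k|+\sum_{v\in\mc V}\sum_y\min\{\eta,|\Delta_vf_k(y)|\}+\sum_{3Q\not\subset\{|y|\le\varrho/2\}}E(Q;f_k).
\end{equation}

In each grid let $S_i(f)$ be the sum of $|\int_P\nabla f|$ over the cubes of side $2^i$, and let $S_\infty=\lim_{i\to\infty}S_i$. These are seminorms bounded by $\|\nabla f\|_1$. The sum of $d_j(R)$ over the cubes of side at least $2^i$ equals
\[
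S_{i-1}+\dots+S_{i-j}-jS_\infty,
\]
so it depends continuously on $f$, as does each of its terms. By Scheff\'e's lemma, $E(\,\cdot\,;f_k)\to E(\,\cdot\,;f)$ in $l^1$ over the cubes.

The right-hand side of \eqref{tail} therefore converges to the same expression for $f$. That expression is as small as we wish if we take $\eta$ small and then $\varrho$ large. This completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

\subsection{Upper bound}
Let $f\ge0$ and $L\ge2$. For $t\le L$, translating the ball gives
\[
A_{B(x,t)}f-Mf(x+e)\lesssim\sum_{|m|\lesssim L}(1+|m|)^{-d}|\Delta_ef(x+m)|.
\]
For $t>L$ we use the inclusion $B(x,t)\subset B(x+e,t+C)$, as in \cite{CH,CM}. The same difference is then at most
\[
\Big(\frac1{N(t)}-\frac1{N(t+C)}\Big)\sum_{B(x,t)}f\lesssim\sum_m(L+|m|)^{-d-1}f(x+m).
\]
Hence $\|\nabla Mf\|_{l^1}\lesssim\|\nabla f\|_{l^1}\log L+\|f\|_{l^1}/L$, and this passes to signed $f$. Take $L=e+\|f\|_{l^1}/\|\nabla f\|_{l^1}$.

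\subsection{The counterexample}
We exploit the fact that the shadow boundary of a convex body may be an arbitrary continuous graph.

Write $z=(z',z_d)$ and $\hat z'=z'/|z'|$. For a continuous odd function $\zeta$ on the unit sphere of $\R^{d-1}$, put
\[
\Sigma_r(\zeta)=\sum_{z'\in\Z^{d-1},\ 2\le|z'|\le r}|z'|^{1-d}\,\big|\zeta(\widehat{z'+e_1})-\zeta(\hat z')\big|.
\]
Assign independent random signs to the finitely many antipodal pairs of directions that occur, and extend to an odd continuous function bounded by $1$. Since $d\ge3$, this shows that the seminorm $\Sigma_r$ has norm $\gtrsim\log r$. By the uniform boundedness principle there is $\zeta$ with $|\zeta|\le\frac12$ and
\begin{equation}\label{ubp}
\limsup_{L\to\infty}\ \Sigma_{\sqrt L}(\zeta)/\varphi(L^{d+1})=\infty,
\end{equation}
where $L$ runs over the integers.

Let $K$ be the convex hull of the graph of $\zeta$ and the points $\pm e_d$. It is a symmetric convex body. The only point of $K$ above a unit vector $\omega\in\R^{d-1}$ is $(\omega,\zeta(\omega))$. Thus, for $z'\ne0$, the convex function $s\mapsto\|(z',s)\|$ has its unique minimum at $\xi(z')=|z'|\zeta(\hat z')$. Consequently
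\begin{equation}\label{order}
\|z+e_d\|>\|z\|\ \text{ if }z_d\ge\xi(z'),\qquad\|z+e_d\|<\|z\|\ \text{ if }z_d\le\xi(z')-1.
\end{equation}

Let $\mc G$ be the set of points of $L\Z^d$ in the middle half of the cube $[0,L^d]^d$, and put
\[
f=\mathbf 1_{[0,L^d]^d}+\sum_{y\in\mc G}\big(\mathbf 1_{\{y\}}-\mathbf 1_{\{y+e_d\}}\big)\ge0.
\]
Then $\|\nabla f\|_{l^1}\approx\#\mc G\approx L^{d(d-1)}$ and $\|f\|_{l^1}/\|\nabla f\|_{l^1}\approx L^d$.

Consider $x=y-z$ with $y\in\mc G$ and $|z|\lesssim\sqrt L$. A ball centered at $x$ of radius at most $cL$ lies in the cube and meets no dipole other than the one at $y$. A ball of larger radius $t$ meets $O((t/L)^{d-1})$ vertical lines carrying dipoles. On each of these lines the dipoles contribute at most $1$, so the average of $f$ over such a ball is at most $1+CL^{-d}$. Hence
\[
Mf(x)\ge1+1/N(\|z\|)\ \text{ in the first case of \eqref{order}},\qquad Mf(x)\le1+CL^{-d}\ \text{ in the second}.
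\]

Let $2\le|z'|\le\sqrt L$. The points $(z',z_d)$ and $(z'+e_1,z_d)$ fall in different cases for at least
\[
|\xi(z'+e_1)-\xi(z')|-2\ge|z'|\,\big|\zeta(\widehat{z'+e_1})-\zeta(\hat z')\big|-3
\]
integers $z_d$, all of size $O(|z'|)$. For large $L$, each of them contributes $\gtrsim|z'|^{-d}$ to the variation of $Mf$. Summing over $z'$ and $y$ gives
\[
\|\nabla Mf\|_{l^1}/\|\nabla f\|_{l^1}\ge c\,\Sigma_{\sqrt L}(\zeta)-C.
\]
Part (ii) now follows from \eqref{ubp}.

\section{Proof of Theorem \ref{thm3}}

Let $\mc M$ denote either operator. First let $f$ be Lipschitz and compactly supported, so that $\mc Mf$ is Lipschitz and vanishes at infinity. Let $F^h$ be the maximum of $|f|$ and of its averages over the admissible balls of radius at least $h\ell_0$. Rescaling \eqref{goal} gives $\|\Delta_{he_j}F^h\|_{L^1}\lesssim h\|\nabla f\|_{L^1}$. Since $F^h\to\mc Mf$ uniformly as $h\to0$, we obtain \eqref{HO}.

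For general $f\in W^{1,1}$ we may assume $f\ge0$. Choose Lipschitz, compactly supported $f_k\ge0$ converging to $f$, with $\sum_k\|f_{k+1}-f_k\|_{W^{1,1}}<\infty$. Put $h_k=\mc M(f_{k+1}-f_k)$. The supremum of $h_k$ on a line is at most its variation there. By the case just proved, the sum of these suprema is integrable over the lines parallel to a given axis.

On almost every such line, therefore, $\mc Mf_k\to\mc Mf$ uniformly, the $f_k$ converge uniformly to an absolutely continuous representative of $f$, and the averages of $f$ over shrinking balls converge to that representative. In particular $\mc Mf$ is locally integrable, and it is continuous on almost every line. By Fatou's lemma, the integral of its variations along these lines is $O(\|\nabla f\|_{L^1})$.

Absolute continuity now follows as in \cite{AP}; see \cite{LW} for a related result. At each point of such a line, $\mc Mf$ equals either $f$ or the maximal function over radii at least $1/j$, for some integer $j$. The latter functions are Lipschitz. So the restriction of $\mc Mf$ to the line maps null sets to null sets, and it is absolutely continuous by the Banach--Zarecki theorem. Hence $\mc Mf\in W^{1,1}_{\rm loc}(\R^d)$ and \eqref{HO} holds.

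\end{document}
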